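\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{prob}{Problem}[section]
\numberwithin{equation}{section}

\def\KK{{\mathrm K}}
\def\RR{{\mathrm R}}
\def\CP{\mathbb{CP}}
\def\Sp{\mathbb{S}}
\def\osc{\operatorname{osc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[An obstruction to deforming nonnegative curvature]{An Obstruction to Deforming Nonnegative Curvature on $\CP^2\#\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the nonnegatively curved metrics of Cheeger and Totaro on $\CP^2\#\CP^2$ cannot be deformed to positive sectional curvature, in contrast with the product metric on $\Sp^2\times\Sp^2$. More generally, take any nonnegatively curved metric on $\CP^2\#\CP^2$ with a Killing field, and its connected component in the space of nonnegatively curved metrics. In a $C^2$ neighborhood of this whole component, every nonnegatively curved metric has a flat totally geodesic Klein bottle through every point. No symmetry is required of the deformed metrics. Consequently, either $\CP^2\#\CP^2$ has no metric of positive sectional curvature, or its moduli space of nonnegatively curved metrics is disconnected.
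\end{abstract}
\maketitle

\section{Introduction}
Little is known about the difference between positive and nonnegative sectional curvature $\KK$. For closed simply connected manifolds, the known topological obstructions to $\KK>0$ are all obstructions to $\KK\geq0$ as well; see \cite{Ziller}. The traditional test case was H. Hopf's conjecture that $\Sp^2\times\Sp^2$ has no metric with $\KK>0$. It was disproved by S. Brendle and P.-K. Hung \cite{BH}, who first move the product metric through nonnegatively curved metrics and then make a small perturbation. A second proof is given in \cite{FW}, and positively curved metrics on $\Sp^2\times\Sp^3$ and $\Sp^3\times\Sp^3$ are constructed in \cite{GFL1,GFL2}. It is natural to ask whether such a procedure always succeeds.

\begin{prob}\label{problem}
Let $(M,g)$ be closed and simply connected with $\KK\geq0$. Can $g$ be joined, through metrics with $\KK\geq0$, to a metric that is a limit of metrics with $\KK>0$?
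\end{prob}

We show that the answer is negative in dimension four, for a manifold with definite intersection form. X. Cao and H. Tran \cite{CT} proved that several pinching conditions force a four-manifold to be definite. By \cite{Donaldson,Freedman}, a simply connected definite four-manifold is homeomorphic to $\Sp^4$ or to a connected sum of copies of $\CP^2$. The first of these for which the existence of a positively curved metric is unknown is $\CP^2\#\CP^2$; the question is raised, for instance, in \cite{DRF}. This manifold admits positive biorthogonal curvature \cite{Bettiol}. It also carries metrics with $\KK\geq0$, constructed by J. Cheeger \cite{Cheeger} and B. Totaro \cite{Totaro}, and these have Killing fields.

Write $\mathcal M(M)$ for the space of smooth metrics on $M$ with $\KK\geq0$, in the $C^2$ topology. Our main result is the following.

\begin{theorem}\label{main}
Let $M=\CP^2\#\CP^2$, let $g_0\in\mathcal M(M)$ have a non-trivial Killing field, and let $\mathcal C$ be the connected component of $g_0$ in $\mathcal M(M)$. There is a $C^2$-open set $\mathcal U\supset\mathcal C$ of Riemannian metrics with the following property. If $g\in\mathcal U$ has $\KK\geq0$, then every point of $(M,g)$ lies on an embedded, flat, totally geodesic Klein bottle.

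In particular, no metric in $\mathcal C$ is a $C^2$ limit of positively curved metrics.
\end{theorem}

\begin{remark}
The closest earlier result is due to D. Burago and H. Qiu \cite{BQ}, who extended a theorem of J.-P. Bourguignon, A. Deschamps and P. Sentenac \cite{BDS} on analytic variations. They show that a metric with $\KK\geq0$ which is $C^{12}$-close to a product of two $2$-spheres without Killing fields is itself a product. That obstruction is local. Such products are joined in $\mathcal M(\Sp^2\times\Sp^2)$ to the round product, which is a limit of positively curved metrics \cite{BQ}. To our knowledge, Theorem \ref{main} is the first obstruction on a simply connected manifold that covers an entire component.
\end{remark}

W.-Y. Hsiang and B. Kleiner \cite{HK} proved that a closed orientable four-manifold with $\KK>0$ and a Killing field is homeomorphic to $\Sp^4$ or $\CP^2$. The example of Brendle and Hung shows that this theorem is not stable under perturbation of the metric. For definite manifolds it is stable.

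\begin{coro}\label{stableHK}
Let $M$ be a closed simply connected four-manifold with definite intersection form. Suppose that a sequence of positively curved metrics on $M$ converges in $C^2$ to a smooth metric with a non-trivial Killing field. Then $M$ is diffeomorphic to $\Sp^4$ or $\CP^2$.
\end{coro}

We do not decide whether $\CP^2\#\CP^2$ has a positively curved metric in some other component. We do obtain the following alternative.

\begin{coro}\label{alternative}
Either $\CP^2\#\CP^2$ admits no metric with $\KK>0$, or the quotient of $\mathcal M(\CP^2\#\CP^2)$ by the diffeomorphism group is disconnected.
\end{coro}

A deformation need not preserve a Killing field. The proof follows instead a pattern of minimal geodesics, whose definition involves no symmetry.

\begin{definition}\label{necklace}
A \emph{necklace} in a Riemannian four-manifold consists of four distinct points $p_i$, $i\in\mathbb Z/4$, and orthogonal splittings into planes
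\[T_{p_i}M=\Pi_{i,i-1}\oplus\Pi_{i,i+1},\]
such that every unit vector of $\Pi_{ij}$ is the initial velocity of a minimal geodesic from $p_i$ to $p_j$.
\end{definition}

These geodesics sweep out a cycle of four $2$-spheres, which explains the name. Theorem \ref{main} combines the next three statements.

\begin{theorem}\label{kleinthm}
Let $(M,g)$ be a closed oriented definite four-manifold with $\KK\geq0$ and a necklace. Then every point of $M$ lies on an embedded, flat, totally geodesic Klein bottle.
\end{theorem}

\begin{theorem}\label{openthm}
Let $M$ be a closed oriented definite four-manifold. The metrics that have a necklace form an open and closed subset of $\mathcal M(M)$.
\end{theorem}

\begin{theorem}\label{circlethm}
Every metric on $\CP^2\#\CP^2$ with $\KK\geq0$ and a non-trivial Killing field has a necklace.
\end{theorem}

\begin{remark}
Theorem \ref{openthm} is the main step, and it is false for $\Sp^2\times\Sp^2$. Theorem \ref{circlethm} comes from the equality case of the angle count of \cite{HK}. For four isolated fixed points that case was studied by K. Grove and B. Wilking \cite{GW}, and our argument there follows theirs in part.
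\end{remark}

Let us outline the proof of Theorem \ref{openthm}. A necklace spans a two-torus of flat rectangles with common vertices. Each side of a rectangle depends on a single angle, and definiteness forces the four angles to be $\theta_1$, $\theta_1+\theta_2$, $\theta_2$, $\theta_1-\theta_2$. For a nearby metric we measure the failure of the necklace to close up by a number $N$. Toponogov's theorem gives four linear inequalities for the defects, with errors $o(N)$. A Fourier computation with the four angles shows that all solutions of these inequalities come from moving the vertices, turning the planes and changing the side lengths. After those choices are normalized, we obtain $N=o(N)$, so $N=0$. The general plan of combining a one-sided linear inequality with interpolation also appears in \cite{BQ}. We apply it to distances rather than to the curvature tensor, and for this reason two derivatives of the metric suffice.

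Section \ref{prem} contains comparison results, examples and elementary estimates. Theorem \ref{kleinthm} is proved in Section \ref{rect}. Section \ref{linear} solves the linear problem, and Section \ref{nearby} proves Theorem \ref{openthm}. In Section \ref{circle} we prove Theorem \ref{circlethm} and deduce Theorem \ref{main} and its corollaries.

\section{Preliminaries}\label{prem}
All manifolds are closed and connected, and all metrics are smooth. We write $\Sp^1=\mathbb R/2\pi\mathbb Z$ and $T=\Sp^1\times\Sp^1$. An oriented four-manifold is \emph{definite} if every non-zero class in $H_2(M;\mathbb R)$ has non-zero self-intersection.

\subsection{\textbf{Comparison Geometry}}
A vector $V\in T_xM$ is a \emph{logarithm} of $p$ if $\exp_xV=p$ and $|V|=d(x,p)$. If $p$ is not a cut point of $x$, the logarithm is unique. It is then denoted by $\log_xp$, and the gradient of $\frac12d(\cdot,p)^2$ at $x$ is $-\log_xp$.

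Assume $\KK\geq0$. We use two forms of Toponogov's theorem. If $V$ is a logarithm of $p$ at $x$, then
\begin{equation}\label{hinge}
d(p,\exp_xY)\leq|V-Y|\qquad\text{for all }Y\in T_xM.
\end{equation}
If $m$ is the midpoint of a geodesic of length $L$ from $p$ to $q$, minimal or not, then
\begin{equation}\label{midpoint}
d(x,m)^2\geq\tfrac12d(x,p)^2+\tfrac12d(x,q)^2-\tfrac14L^2\qquad\text{for all }x\in M.
\end{equation}

The next lemma is an equality case of the inequality of Lang--Schroeder and Sturm \cite{LS,Sturm}. We include the short proof.

\begin{lemma}\label{hull}
Suppose $\KK\geq0$. Let $V_1,\dots,V_4$ be logarithms of $p_1,\dots,p_4$ at $x$, with $\sum V_i=0$ and $|V_i-V_j|=d(p_i,p_j)$ for all $i,j$. Then $\exp_x$ preserves distances on the convex hull of the $V_i$.
\end{lemma}
\begin{proof}
Let $Y=\sum w_iV_i$ with $w_i>0$ and $\sum w_i=1$. Let $W_i$ be logarithms of $p_i$ at $y=\exp_xY$. By (\ref{hinge}), $|W_i|\leq|V_i-Y|$ and $|W_i-W_j|\geq|V_i-V_j|$. Hence
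\[\Big|\sum w_iW_i\Big|^2=\sum w_i|W_i|^2-\sum_{i<j}w_iw_j|W_i-W_j|^2\leq\Big|\sum w_i(V_i-Y)\Big|^2=0.\]
So $\sum w_iW_i=0$ and $d(y,p_i)=|V_i-Y|$. Let $Y'$ be another such combination, let $y'=\exp_xY'$, and let $Z$ be a logarithm of $y'$ at $y$. Then
\begin{align*}
|Y'-Y|^2+\sum w_i|V_i-Y|^2&=\sum w_i\,d(y',p_i)^2\leq\sum w_i|Z-W_i|^2\\
&=|Z|^2+\sum w_i|V_i-Y|^2.
\end{align*}
Thus $d(y,y')\geq|Y-Y'|$. The case $Y'=0$ shows that $Y$ is a logarithm of $y$, and then (\ref{hinge}) gives the opposite inequality. The boundary of the hull follows by continuity.
\end{proof}

A distance preserving image of a planar rectangle is flat and totally geodesic. Let $\gamma$ be a segment in it, and let $Z$ be a constant vector field of the rectangle. Then $Z$ is parallel along $\gamma$ and $\RR(Z,\gamma')\gamma'=0$. Therefore
\begin{equation}\label{affine}
\ip JZ\text{ is an affine function for every Jacobi field $J$ along $\gamma$.}
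\end{equation}

\subsection{\textbf{Convergence of Metrics}}
The following standard facts are all that we need from $C^2$ convergence.

\begin{lemma}\label{convergence}
Let $g_n\to g$ in $C^2$. The distance functions converge uniformly, and the exponential maps converge in $C^1$ on compact subsets of $TM$. Suppose that $p$ is not a cut point of $x$ for $g$. Then for $(x',p')$ in a fixed neighborhood of $(x,p)$ and all large $n$:
\begin{enumerate}
\item exactly one vector of $T_{x'}M$ near $\log_xp$ is sent to $p'$ by the exponential map of $g_n$, and it is the unique $g_n$-logarithm of $p'$;
\item these logarithms converge in $C^1$, and the squared distances converge in $C^2$.
\end{enumerate}
In particular, the injectivity radii of $g_n$ are bounded away from zero.
\end{lemma}
\begin{proof}
The geodesic equations converge in $C^1$, hence so do their flows. The inverse function theorem therefore applies near $\log_xp$, uniformly in $n$. If $(x_n,p_n)\to(x,p)$, then any $g_n$-logarithms of $p_n$ at $x_n$ converge to the unique $g$-logarithm of $p$ at $x$. This proves (1) and the convergence of the logarithms. The gradient of the squared distance is given by the logarithms, so (2) follows.
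\end{proof}

\subsection{\textbf{Examples}}
Cheeger \cite{Cheeger} constructs on the complement of a ball in $\CP^2$ a $\mathrm U(2)$-invariant metric with $\KK\geq0$, which near the boundary is the product of a round $\Sp^3$ and an interval. Two copies glued by $(z_1,z_2)\mapsto(z_1,\bar z_2)$ give $\CP^2\#\CP^2$, and the diagonal torus still acts by isometries.

Totaro \cite{Totaro} describes $\CP^2\#\CP^2$ as the quotient of $\Sp^3\times\Sp^3\subset\mathbb C^2\times\mathbb C^2$ by a free torus action, which can be written
\[(z,w)\cdot(x_1,x_3;x_2,x_4)=(z\bar wx_1,\,zwx_3;\,zx_2,\,wx_4).\]
The quotient metric has $\KK\geq0$, and the remaining coordinate rotations give an isometric action of a two-torus.

The round product $\Sp^2\times\Sp^2$ has a necklace whose vertices are the four pairs of poles. It is a smooth limit of positively curved metrics \cite{BQ}, and by Section \ref{rect} these have no necklace. So the topological assumption in Theorem \ref{openthm} cannot be dropped.

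\subsection{\textbf{Basic Estimates}}
For a sequence $F_n\geq0$, the symbols $O(F_n)$ and $o(F_n)$ stand for quantities bounded by $CF_n$ and by $\epsilon_nF_n$, where $\epsilon_n\to0$. These bounds are uniform in all other variables, and $F_n=0$ is allowed. The first estimate is a version of Landau's interpolation inequality.

\begin{lemma}\label{landau}
Let $\Sigma$ be $\Sp^1$ or $T$, and let smooth maps $x_n:\Sigma\to M$ converge in $C^1$ to a smooth map $x$. Let $\Phi_n\to\Phi$ in $C^2$ near $x(\Sigma)$, and assume that $\nabla\Phi=0$ on $x(\Sigma)$. If $\osc(\Phi_n\circ x_n)=O(N_n)$ with $N_n\to0$, then
\[|d(\Phi_n\circ x_n)|\leq o(\sqrt{N_n})+o(|\nabla\Phi_n|\circ x_n).\]
\end{lemma}
\begin{proof}
We may assume $N_n>0$. Work in finitely many charts, and put $G_n=(D\Phi_n)\circ x_n$. Then $G_n\to0$ in $C^1$. Choose $\epsilon_n\to0$ larger than $\sqrt{N_n}$, $\|G_n\|_{C^1}$ and $\|x_n-x\|_{C^1}$. For a unit vector $v$ and small $\eta>0$, integration along a segment gives
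\begin{multline*}
\big|\Phi_n(x_n(\theta+\eta v))-\Phi_n(x_n(\theta))-\eta\,G_n(\theta)\cdot\partial_vx_n(\theta)\big|\\
\leq C\epsilon_n\eta^2+C\eta(\epsilon_n+\eta)|G_n(\theta)|.
\end{multline*}
Take $\eta=\sqrt{N_n/\epsilon_n}$, which tends to zero, and divide by $\eta$.
\end{proof}

\begin{lemma}\label{weak}
Let $f_n\to f$ weak-$*$ in $L^\infty(\Sp^1)$. Suppose that $\tau_n:\Sp^1\to\Sp^1$ converge in $C^1$ to a map $\tau$ with nowhere vanishing derivative. Then $f_n\circ\tau_n\to f\circ\tau$ weak-$*$. The same holds if $\tau_n:T\to\Sp^1$ converge in $C^1$ to a non-zero homomorphism $\tau$.
\end{lemma}
\begin{proof}
For continuous $w$ we have $\int w\,(f_n\circ\tau_n)=\int w_nf_n$, where the functions $w_n(t)=\sum_{\tau_n(s)=t}w(s)/|\tau_n'(s)|$ converge uniformly. This proves the first claim. The second follows from Fubini's theorem and dominated convergence.
\end{proof}

\section{Flat Rectangles}\label{rect}
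In this section $(M,g)$ is a four-manifold with $\KK\geq0$. We determine the geometry of a necklace and prove Theorem \ref{kleinthm}. Given $a,b>0$, we always write $D=\sqrt{a^2+b^2}$.

\begin{lemma}\label{distances}
The vertices of a necklace have the same mutual distances as the consecutive vertices of a Euclidean rectangle.
\end{lemma}
\begin{proof}
Take a minimal geodesic from $p_1$ to $p_3$. At either end, its angles with the two planes of the splitting add up to $\pi/2$. Consider the Euclidean comparison triangles of $p_1p_2p_3$ and $p_1p_4p_3$. By (\ref{hinge}), their two angles at $p_1$ have sum at most $\pi/2$, and so do their two angles at $p_3$. The angles at $p_2$ and $p_4$ are each at most $\pi/2$. The six angles add up to $2\pi$, so equality holds throughout. With $L_i=d(p_i,p_{i+1})$, we get
\[d(p_1,p_3)^2=L_1^2+L_2^2=L_3^2+L_4^2.\]
In the same way $d(p_2,p_4)^2=L_2^2+L_3^2=L_4^2+L_1^2$. Hence $L_1=L_3$ and $L_2=L_4$.
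\end{proof}

Let $E_{ij}$ be the set of initial unit vectors of minimal geodesics from $p_i$ to $p_j$. The next proposition applies to every necklace. Its slightly weaker hypotheses will be useful in Section \ref{circle}.

\begin{prop}\label{filling}
Suppose that $a,b>0$ and
\begin{gather*}
d(p_1,p_2)=a\leq d(p_3,p_4),\qquad d(p_2,p_3)=d(p_4,p_1)=b,\\
d(p_1,p_3)=d(p_2,p_4)=D.
\end{gather*}
Suppose also that splittings as in Definition \ref{necklace} exist at $p_1$ and $p_2$. Then:
\begin{enumerate}
\item for all unit vectors $e\in\Pi_{12}$ and $e'\in\Pi_{14}$, the map $(r,s)\mapsto\exp_{p_1}(re+se')$ preserves distances on $[0,a]\times[0,b]$ and sends the corners to $p_1,\dots,p_4$;
\item the four points form a necklace, and each $E_{ij}$ with $j=i\pm1$ is exactly the unit circle of $\Pi_{ij}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $x=\exp_{p_1}\frac12(ae+be')$. By (\ref{hinge}), $x$ is within $D/2$ of $p_1$, $p_2$ and $p_4$. So it is the midpoint of a minimal geodesic from $p_2$ to $p_4$. Write the corresponding logarithm of $p_4$ at $p_2$ as $a'f+b'f'$, with unit vectors $f\in\Pi_{21}$, $f'\in\Pi_{23}$ and $a',b'\geq0$. Then (\ref{hinge}) gives
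\[b^2=d(p_4,p_1)^2\leq D^2-2aa'+a^2,\qquad a^2\leq d(p_4,p_3)^2\leq D^2-2bb'+b^2.\]
Thus $a'\leq a$ and $b'\leq b$. Since $a'^2+b'^2=D^2$, both are equalities, and $d(p_3,p_4)=a$. Moreover $d(x,p_3)\leq\frac12|af-bf'|=D/2$. So $x$ is also the midpoint of a minimal geodesic from $p_1$ to $p_3$.

The vectors $V_i=\log_xp_i$ have length $D/2$ and satisfy $V_3=-V_1$, $V_4=-V_2$. We have $|V_1-V_2|\geq a$ and $|V_2-V_3|\geq b$, and the squares of these two lengths add up to $D^2$. Hence both are equalities, and Lemma \ref{hull} provides a flat rectangle with vertices $p_i$ and center $x$.

All six distances are now those of a rectangle. By (\ref{hinge}), any vector of $E_{i,i+1}$ and any vector of $E_{i,i-1}$ make an angle of at least $\pi/2$. So if one of these sets contains the unit circle of a plane, the other lies in the orthogonal plane. In particular $E_{12},E_{14},E_{21},E_{23}$ are exactly the given circles. The sides of our rectangle therefore leave $p_1$ in $\Pi_{12}$ and $\Pi_{14}$. Since $\log_{p_1}x=\frac12(ae+be')$, their directions are $e$ and $e'$. This proves (1).

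Now fix $e'$ and vary $e$. By (1), parallel transport along the side from $p_1$ to $p_4$ maps $E_{12}$ into $E_{43}$. So $E_{43}$ contains a great circle, and $E_{41}$ lies in the orthogonal great circle. Reversing geodesics maps the circle $E_{14}$ continuously and injectively into $E_{41}$, so $E_{41}$ is that whole circle. This proves (2) at $p_4$, and the argument at $p_3$ is symmetric.
\end{proof}

From now on, a \emph{rectangle} of a necklace is a distance preserving map $[0,a]\times[0,b]\to M$ with corners $p_1,\dots,p_4$. Its \emph{side $i$} joins $p_i$ to $p_{i+1}$ and has length $L_i$, where $L_1=L_3=a$ and $L_2=L_4=b$. The next proposition is where definiteness enters.

\begin{prop}\label{angles}
Suppose that $M$ is definite and has a necklace. After a cyclic relabeling of the vertices, the set of rectangles can be identified with $T$, and there are unit speed parametrizations $e_{ij}:\Sp^1\to E_{ij}$, with the following property. Side $i$ of the rectangle $\theta\in T$ leaves $p_i$ in the direction $e_{i,i+1}(\chi_i(\theta))$ and leaves $p_{i+1}$ in the direction $e_{i+1,i}(\chi_i(\theta))$, where
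\begin{equation}\label{characters}
\chi_1=\theta_1,\qquad\chi_2=\theta_1+\theta_2,\qquad\chi_3=\theta_2,\qquad\chi_4=\theta_1-\theta_2.
\end{equation}
\end{prop}
\begin{proof}
Choose an angular coordinate on each circle $E_{ij}$. For a rectangle, let $t_{ij}$ be the angle at which its side leaves $p_i$ toward $p_j$. By Proposition \ref{filling}, applied at each vertex, each pair $(t_{i,i-1},t_{i,i+1})$ identifies the set of rectangles with $\Sp^1\times\Sp^1$. The coordinate changes come from the geodesic flow and from parallel transport along side $i$. Hence
\begin{equation}\label{transition}
t_{i+1,i}=\psi_i(t_{i,i+1}),\qquad t_{i+1,i+2}=\pm t_{i,i-1}+\kappa_i(t_{i,i+1}),
\end{equation}
where $\psi_i$ is a diffeomorphism of $\Sp^1$ and $\kappa_i:\Sp^1\to\Sp^1$ is smooth, of some degree $k_i$. Orient the circles so that $\psi_i'>0$.

\emph{Step 1: $k_i\neq0$.} Let $S_i$ be the union of the minimal geodesics from $p_i$ to $p_{i+1}$. It is a smooth embedded sphere, being covered by the exponential images of the open disks of radius $L_i$ in $\Pi_{i,i+1}$ and $\Pi_{i+1,i}$. By (\ref{affine}), its normal planes along each of these geodesics are the parallel translates of $\Pi_{i,i-1}$. So (\ref{transition}) is a clutching function for the normal bundle, and $S_i$ has self-intersection $\pm k_i$.

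A point of $S_{i+1}$ at distance $s$ from $p_{i+1}$ has distance $\sqrt{L_i^2+s^2}$ from $p_i$. So $S_i$ and $S_{i+1}$ meet only at $p_{i+1}$, where they are transverse. Thus $[S_i]\neq0$ in $H_2(M;\mathbb R)$, and definiteness gives $k_i\neq0$.

Let $\Gamma$ be the circle of rectangles with a prescribed side $i$. On $\Gamma$ the angle $t_{i+2,i+3}$ has degree $\pm k_{i+1}\neq0$. Hence every possible side $i+2$ occurs on $\Gamma$.

\emph{Step 2: each $\psi_i$ is a rotation.} Put $\omega_i=|dt_{i,i-1}\wedge dt_{i,i+1}|$ and $\varphi_i=\log\psi_i'(t_{i,i+1})$. The function $\varphi_i$ depends only on side $i$. By (\ref{transition}), $\omega_{i+1}=e^{\varphi_i}\omega_i$, and so
\[\varphi_1+\varphi_2+\varphi_3+\varphi_4=0.\]
Average this over $\Gamma$ with respect to $|dt_{i,i-1}|=|dt_{i+1,i+2}|$. The averages of $\varphi_{i-1}$ and $\varphi_{i+1}$ do not depend on $\Gamma$. So the value of $-\varphi_i$ on $\Gamma$ is, up to a constant, the average of $\varphi_{i+2}$ over $\Gamma$. By Step 1, $\varphi_{i+2}$ takes all of its values on $\Gamma$. Therefore $\osc\varphi_i\leq\osc\varphi_{i+2}$, with strict inequality unless $\varphi_{i+2}$ is constant. Exchanging $i$ and $i+2$, we see that all $\varphi_i$ are constant. Thus $\psi_i'=1$.

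\emph{Step 3: the angles are linear.} Choose the origins so that all $t_{ij}$ vanish on one fixed rectangle. Then $t_{i,i+1}=t_{i+1,i}$, and we call this function $\chi_i$. All $\omega_i$ equal one density $\omega$, and
\[|d\chi_{i-1}\wedge d\chi_{i+1}|=|\kappa_i'(\chi_i)|\,\omega=|\kappa_{i+2}'(\chi_{i+2})|\,\omega.\]
The pair $(\chi_i,\chi_{i+2})$ takes every value, so $|\kappa_i'|$ is constant and $\kappa_i(t)=k_it$. Hence the $\chi_i$ are integral linear forms in the coordinates $(\chi_1,\chi_2)$.

Their determinants $[ij]=\det(\chi_i,\chi_j)$ equal $\pm1$ for adjacent indices, and $[13]$ and $[24]$ are non-zero by Step 1. The identity
\[[13][24]=[12][34]+[14][23]\]
gives $[13][24]=\pm2$. After a cyclic relabeling, $[13]=\pm1$. Then $\chi_2$ and $\chi_4$ are independent forms of the type $\pm\chi_1\pm\chi_3$. Reversing some of the orientations gives (\ref{characters}).
\end{proof}

\begin{proof}(\textbf{of Theorem \ref{kleinthm}})
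Any geodesic from $p_1$ runs inside a rectangle until it reaches a point $y$ of side $2$ or side $3$. The other rectangles containing that side give other minimal geodesics from $p_1$ to $y$. So the geodesic does not minimize beyond $y$. It follows that the rectangles cover $M$.

Fix $\theta$ and consider the union of the four rectangles $\theta+\{0,\pi\}^2$. At each vertex $p_i$ they are the images under $\exp_{p_i}$ of the four quadrants of a planar rectangle $[-a,a]\times[-b,b]$, whose interior is embedded and whose boundary goes to the cut locus of $p_i$. These four interiors cover the union, which is therefore a closed, embedded, flat, totally geodesic surface.

Crossing side $1$, $2$ or $3$ changes $\theta$ by $(0,\pi)$, $(\pi,\pi)$ or $(\pi,0)$, respectively. Each crossing reverses the orientation induced from $[0,a]\times[0,b]$, and the three together return to the initial rectangle. So the surface is not orientable, and it is a Klein bottle.
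\end{proof}

\section{Infinitesimal Rigidity}\label{linear}
In this section and the next, $M$ is definite and $g\in\mathcal M(M)$ has a necklace, labeled as in Proposition \ref{angles}. For adjacent indices $i,j$, we let $k$ be the other neighbor of $j$ and $l$ the other neighbor of $i$. Thus $l,i,j,k$ are consecutive. We write $L_{ij}$ and $\chi_{ij}$ for the length and the angle of the side joining $p_i$ and $p_j$, and we put $z(t)=(\cos t,\sin t)$.

A \emph{configuration} for a metric $g'$ consists of four points $p_i$, a $g'$-orthonormal frame at each of them, and two lengths $a,b$. We record the frame at $p_i$ as two orthogonal great circles $e_{i,i-1}(t)$ and $e_{i,i+1}(t)$, and we define $L_{ij}$ from $a,b$ as before. The Gram--Schmidt process identifies the configurations for $g'$ with those for $g$, which form a finite-dimensional manifold. The necklace of $g$ is a configuration $c_0$.

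For $(g',c)$ near $(g,c_0)$ define, using the metric $g'$,
\begin{gather*}
m_{ij}(t)=\exp_{p_i}\big(\tfrac12L_{ij}e_{ij}(t)\big),\qquad q_{ij}(t)=\exp_{p_i}\big(L_{ij}e_{ij}(t)\big),\\
\Delta_{ij}(t)=\log_{p_j}q_{ij}(t).
\end{gather*}
The vector $\Delta_{ij}$ records by how much a geodesic misses $p_j$. Define $h_{ij}:\Sp^1\to\mathbb R$ and $u_{ij}:\Sp^1\to\mathbb R^2$ by
\begin{equation}\label{defect}
\begin{split}
h_{ij}(t)&=L_{ij}\big(d(m_{ij}(t),p_j)-\tfrac12L_{ij}\big),\\
\ip{u_{ij}(t)}{z(s)}&=L_{jk}\ip{\Delta_{ij}(t)}{e_{jk}(s)}\quad\text{for all }s.
\end{split}
\end{equation}
The eight pairs $(h_{ij},u_{ij})$ form the \emph{defect} $\mathcal D(g',c)\in L^2(\Sp^1,\mathbb R^3)^8$. We have $\mathcal D(g,c_0)=0$. Let $\mathcal G$ be the image of the derivative of $c\mapsto\mathcal D(g,c)$ at $c_0$. It is a finite-dimensional space of smooth functions.

To any collection $(h_{ij},u_{ij})$ of bounded measurable functions we attach the following functions on $T$:
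\begin{equation}\label{HU}
\begin{gathered}
H_{ij}=h_{ij}\circ\chi_{ij},\qquad U_{ij}=\ip{u_{ij}\circ\chi_{ij}}{z(\chi_{jk})},\\
H_i=H_{i,i+1},\qquad C_i=U_{i,i+1}+U_{i,i-1},\\
I_i=H_i-H_{i+2}+C_i+C_{i+1}.
\end{gathered}
\end{equation}
One may think of $H_i/L_i$ as the change in the length of side $i$, and of $C_i/(ab)$ as the change in the angle at $p_i$. Then $I_i\geq0$ says, to first order, that side $i+2$ is no longer than it would be in the plane.

\begin{prop}\label{linearprop}
If $h_{ij}=h_{ji}$ and $I_i\geq0$ almost everywhere for all $i$ and $j=i\pm1$, then $(h_{ij},u_{ij})\in\mathcal G$.
\end{prop}
\begin{proof}
We first compute $\mathcal G$. A tangent vector at $c_0$ consists of vectors $w_i\in T_{p_i}M$, skew-symmetric maps $A_i$ of $T_{p_i}M$, and numbers $\dot a,\dot b$. The geodesic from $p_i$ toward $p_j$ varies by the Jacobi field with $J(0)=w_i$ and $J'(0)=A_ie_{ij}$. Here and below $e_{ij}$ stands for $e_{ij}(\chi_{ij})$. Parallel transport along this side sends $e_{il}$ to $e_{jk}$. By (\ref{affine}) and the first variation formula, the corresponding element of $\mathcal G$ has
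\begin{equation}\label{gauge}
\begin{split}
H_{ij}&=-L_{ij}\big(\ip{w_i}{e_{ij}}+\ip{w_j}{e_{ji}}+\dot L_{ij}\big),\\
U_{ij}&=L_{jk}\big(\ip{w_i}{e_{il}}-\ip{w_j}{e_{jk}}\big)+ab\,\ip{A_ie_{ij}}{e_{il}}.
\end{split}
\end{equation}
The terms with $A_i$ cancel in $C_i$, which leaves
\begin{equation}\label{gaugeC}
\begin{split}
C_i={}&L_i\big(\ip{w_i}{e_{i,i+1}}-\ip{w_{i-1}}{e_{i-1,i-2}}\big)\\
&+L_{i+1}\big(\ip{w_i}{e_{i,i-1}}-\ip{w_{i+1}}{e_{i+1,i+2}}\big).
\end{split}
\end{equation}
Substitution shows that elements of $\mathcal G$ satisfy $h_{ij}=h_{ji}$ and $I_i=0$. So we are free to subtract them from the given collection.

We use Fourier series on $T$, with frequencies $\xi=n_1\theta_1+n_2\theta_2$. The frequencies of $H_i$ are multiples of $\chi_i$. Those of $U_{ij}$ lie in $\pm\chi_{jk}+\mathbb Z\chi_{ij}$, so they satisfy
\begin{equation}\label{support}
\det(\xi,\chi_{ij})=\pm1.
\end{equation}
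In particular $I_i+I_{i+2}=C_1+C_2+C_3+C_4$ has mean zero. As both terms on the left are nonnegative, $I_i=0$ for all $i$.

The four terms of (\ref{gaugeC}) have the distinct frequencies $\pm\chi_i$, $\pm\chi_{i+2}$, $\pm\chi_{i-1}$, $\pm\chi_{i+1}$. The first and third terms involve the two components of $w_i$. By choosing $w_i$, $\dot a$ and $\dot b$, we may therefore assume
\begin{equation}\label{normal}
\widehat C_i(\pm\chi_i)=\widehat C_i(\pm\chi_{i-1})=0,\qquad\widehat H_1(0)=\widehat H_2(0)=0.
\end{equation}
We claim that all coefficients $\widehat H_j(\xi)$ and $\widehat C_j(\xi)$ now vanish. There are four cases.
\begin{enumerate}
\item Let $\xi=0$. All $\widehat C_j$ vanish by (\ref{support}). Then (\ref{normal}) and $I_1=I_2=0$ show that all $\widehat H_j$ vanish.
\item Let $\xi=\pm\chi_i$. We have $\widehat H_j=0$ for $j\neq i$, and $\widehat C_i=\widehat C_{i+1}=0$ by (\ref{normal}). The equations $I_i=I_{i+1}=I_{i-1}=0$ give $\widehat H_i=\widehat C_{i+2}=\widehat C_{i-1}=0$.
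\item Let $\xi=n\chi_i$ with $|n|\geq2$. All $\widehat C_j$ vanish by (\ref{support}), and $\widehat H_j=0$ for $j\neq i$. Then $I_i=0$ gives $\widehat H_i=0$.
\item Let $\xi$ be a multiple of no $\chi_i$. All $\widehat H_j$ vanish, so $\widehat C_{j+1}=-\widehat C_j$. Suppose that these four numbers are non-zero. Then every vertex lies on a side satisfying (\ref{support}), so two opposite sides satisfy it. For sides $1$ and $3$ this means $|n_1|=|n_2|=1$, that is, $\xi=\pm\chi_2$ or $\pm\chi_4$. For sides $2$ and $4$ it means $|n_1+n_2|=|n_1-n_2|=1$, that is, $\xi=\pm\chi_1$ or $\pm\chi_3$. Both possibilities were excluded.
\end{enumerate}
Thus $H_i=0$ and $U_{i,i+1}=-U_{i,i-1}$. By (\ref{support}) for both sides at $p_i$, the function $U_{i,i+1}$ has only the frequencies $\pm\chi_i\pm\chi_{i-1}$. So it is a bilinear form in $e_{i,i+1}$ and $e_{i,i-1}$, which we may write as $ab\,\ip{A_ie_{i,i+1}}{e_{i,i-1}}$ with $A_i$ skew-symmetric. The functions $H_{ij},U_{ij}$ determine $h_{ij},u_{ij}$, so (\ref{gauge}) shows that the collection lies in $\mathcal G$.
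\end{proof}

\section{Nearby Metrics}\label{nearby}
We keep the notation of Section \ref{linear}. Let $g_n\in\mathcal M(M)$ converge to $g$. Our goal is to show that $g_n$ has a necklace for large $n$.

Let $P$ be the $L^2$-orthogonal projection onto $\mathcal G$. The map $c\mapsto P\mathcal D(g,c)$ vanishes at $c_0$ and is a submersion there. The continuous maps $c\mapsto P\mathcal D(g_n,c)$ converge to it uniformly near $c_0$. By Brouwer degree on small disks transverse to its zero set, there are configurations $c_n\to c_0$ with
\begin{equation}\label{orth}
\mathcal D(g_n,c_n)\perp\mathcal G.
\end{equation}
From now on all objects refer to $(g_n,c_n)$ with $n$ large, and the index $n$ is suppressed. We call $(g,c_0)$ the \emph{model}. Vectors at nearby points are compared in local coordinates.

For $\theta\in T$, put
\[x=x(\theta)=\exp_{p_1}\tfrac12\big(a\,e_{12}(\chi_1)+b\,e_{14}(\chi_4)\big),\quad X_i=\log_{p_i}x,\quad V_i=\log_xp_i.\]
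Define $\rho_{ij}:T\to(0,\infty)$ and $t_{ij}:T\to\Sp^1$ by
\[X_i=\rho_{i,i+1}\,e_{i,i+1}(t_{i,i+1})+\rho_{i,i-1}\,e_{i,i-1}(t_{i,i-1}).\]
In the model, $x$ is the center of the rectangle $\theta$. It is not a cut point of any vertex, nor of the midpoint of any side of that rectangle. Nor is the midpoint of a side a cut point of its ends. So Lemma \ref{convergence} applies to all these pairs. In particular, our definitions make sense, $t_{ij}\to\chi_{ij}$ in $C^1$, and both halves of the geodesic from $p_i$ through $m_{ij}(t)$ to $q_{ij}(t)$ are minimal.

We need three more families of functions on $T$:
\begin{align*}
y_{ij}&=L_{ij}\big(\rho_{ij}-\tfrac12L_{ij}\big),\\
\delta_{ij}&=|X_i-L_{ij}e_{ij}(t_{ij})|^2-d\big(x,q_{ij}(t_{ij})\big)^2,\\
\sigma_i&=\tfrac12\big(|V_i-V_{i+1}|^2-L_i^2\big).
\end{align*}
By (\ref{hinge}), $\delta_{ij}\geq0$. By the definition of $x$, $y_{12}=y_{14}=0$. Let
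\[N=\text{the largest of the supremum norms of all }h_{ij},\ u_{ij},\ y_{ij},\ \delta_{ij},\ \sigma_i.\]
All these functions vanish in the model, so $N\to0$. With $Y_i=y_{i,i+1}+y_{i,i-1}$, we have
\begin{equation}\label{radius}
|V_i|^2=|X_i|^2=\tfrac14D^2+Y_i+O(N^2).
\end{equation}
Finally, for $i\neq j$ put $\Phi_{ij}=\frac12d(\cdot,p_i)^2+\frac12d(\cdot,p_j)^2$. The minimum points of $\Phi_{ij}$ are the midpoints of the minimal geodesics from $p_i$ to $p_j$. For adjacent $i,j$, definition (\ref{defect}) gives
\begin{equation}\label{Phim}
\Phi_{ij}(m_{ij}(t))=\tfrac14L_{ij}^2+\tfrac12h_{ij}(t)+O(N^2).
\end{equation}

The defect sees only three of the four components of $\Delta_{ij}$. The first lemma controls the remaining one well enough to make quadratic errors negligible.

\begin{lemma}\label{small}
For adjacent $i,j$, the vectors $\Delta_{ij}(t)$ and $\nabla\Phi_{ij}(m_{ij}(t))$ are $o(\sqrt N)$. So are $V_1+V_3$ and $V_2+V_4$.
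\end{lemma}
\begin{proof}
Omit the indices $ij$ and the argument $t$. Put
\[G=\nabla\Phi(m)=\log_mq-\log_mp_j.\]
By Lemma \ref{convergence}, $\Delta=\Lambda G+o(|G|)$, where the invertible map $\Lambda$ is the derivative of $\exp_m$ at $\log_mp_j$ in the model. In particular $|G|$ and $|\Delta|$ are comparable.

In the model, the tangent planes of the rectangles containing the given side span a parallel three-dimensional bundle $\mathcal Z$ along that side. The operator $\RR(\cdot,\gamma')\gamma'$ vanishes on $\mathcal Z$, so $\Lambda$ respects the splitting $\mathcal Z\oplus\mathcal Z^\perp$. At $p_j$, the space $\mathcal Z$ is spanned by $e_{ji}(t)$ and $\Pi_{jk}$. At $m$, the line $\mathcal Z^\perp$ is spanned by the non-zero vector $\partial_tm$, by (\ref{affine}).

Return to $g_n$, and let $\nu$ be the unit vector at $p_j$ pointing to $m$. It converges to the model vector $e_{ji}(t)$. Expanding $d(m,q)=L/2$ around $p_j$ gives
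\begin{equation}\label{firstvar}
L\ip\nu\Delta=h+O(|\Delta|^2).
\end{equation}
Since $h$ and $u$ are $O(N)$, the $\mathcal Z$-component of $\Delta$ is $O(N)+o(|\Delta|)$. By (\ref{Phim}) and Lemma \ref{landau},
\[\ip G{\partial_tm}=o(\sqrt N)+o(|G|).\]
So the $\mathcal Z^\perp$-component of $\Delta$ is $o(\sqrt N)+o(|\Delta|)$. Adding the two components and absorbing $o(|\Delta|)$, we find that $\Delta$ and $G$ are $o(\sqrt N)$.

Next let $W=V_1+V_3=-\nabla\Phi_{13}(x)$. By (\ref{radius}), $\osc(\Phi_{13}\circ x)=O(N)$. Lemma \ref{landau} shows that the inner products of $W$ with $\partial_{\theta_1}x$ and $\partial_{\theta_2}x$ are $o(\sqrt N)+o(|W|)$. Furthermore,
\begin{align*}
\ip W{V_1-V_3}&=|V_1|^2-|V_3|^2=O(N),\\
2\ip W{V_2}&=|V_1|^2+2|V_2|^2+|V_3|^2-D^2-2\sigma_1-2\sigma_2=O(N).
\end{align*}
In the model, $V_1-V_3$ and $V_2$ span the tangent plane of the rectangle. Together with $\partial_{\theta_1}x$ and $\partial_{\theta_2}x$ they form a basis, because $x$ is not a cut point of $p_1$. Hence $W=o(\sqrt N)$. The same argument applies to $V_2+V_4$.
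\end{proof}

For the rest of this section, $H_{ij}$, $U_{ij}$, $H_i$, $C_i$ and $I_i$ are defined as in (\ref{HU}), but with
\[H_{ij}=h_{ij}\circ t_{ij},\qquad U_{ij}=\ip{u_{ij}\circ t_{ij}}{z(\chi_{jk})}.\]

\begin{lemma}\label{relations}
The following relations hold uniformly on $T$:
\begin{align}
H_{ij}&=H_{ji}+o(N),\label{r1}\\
\sigma_i&\geq H_i-o(N),\label{r2}\\
\delta_{ij}&=Y_i-Y_j-2y_{ij}+H_{ij}+U_{ij}+o(N),\label{r3}\\
\textstyle\sum_i\sigma_i&=\textstyle\sum_iY_i+o(N).\label{r4}
\end{align}
\end{lemma}
\begin{proof}
Fix $\theta$ and adjacent indices $i,j$. Write $m$, $q$, $\Delta$ for the values of $m_{ij}$, $q_{ij}$, $\Delta_{ij}$ at $t_{ij}(\theta)$. Put $m'=m_{ji}(t_{ji}(\theta))$, $L=L_{ij}$ and $\mu=\exp_x\frac12(V_i+V_j)$. We first show that
\begin{equation}\label{close}
d(m,\mu)+d(m',\mu)=O(\sqrt N).
\end{equation}
By (\ref{midpoint}), the function
\[\Psi=d(\cdot,m)^2-\tfrac12d(\cdot,p_i)^2-\tfrac12d(\cdot,q)^2+\tfrac14L^2\]
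is nonnegative. By (\ref{hinge}), $d(x,m)\leq|X_i-\frac12Le_{ij}(t_{ij})|$, which gives $\Psi(x)\leq\frac12\delta_{ij}\leq N$. The Hessian of $\Psi$ is uniformly bounded on a ball of fixed radius about $x$. A step of length $\sqrt N$ against the gradient therefore shows that $\nabla\Psi(x)=O(\sqrt N)$; if $N=0$, then $x$ is a minimum point and the same conclusion holds. On the other hand,
\[\nabla\Psi(x)=-2\log_xm+V_i+\log_xq=-2\log_xm+V_i+V_j+O(|\Delta|).\]
By Lemma \ref{small} and (\ref{hinge}), $d(m,\mu)=O(\sqrt N)$. Exchanging $i$ and $j$ completes the proof of (\ref{close}).

In the model, $m$ is a minimum point of $\Phi_{ij}$. So on a ball of radius $O(\sqrt N)$ about $m$, the Hessian of $\Phi_{ij}$ is bounded below by $-o(1)$. The gradient at $m$ is $o(\sqrt N)$. Hence
\[\Phi_{ij}(m')\geq\Phi_{ij}(m)-o(N),\qquad\Phi_{ij}(\mu)\geq\Phi_{ij}(m)-o(N).\]
The first inequality also holds with $m$ and $m'$ exchanged, so (\ref{Phim}) gives (\ref{r1}). By (\ref{hinge}), $\Phi_{ij}(\mu)\leq\frac14|V_i-V_j|^2$, so the second inequality gives (\ref{r2}).

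The unit vectors $\nu$ and $e_{ji}(t_{ji})$ point from $p_j$ to $m$ and to $m'$. By (\ref{close}) they differ by $O(\sqrt N)$. Together with (\ref{firstvar}) and Lemma \ref{small}, this gives $L\ip{e_{ji}(t_{ji})}\Delta=H_{ij}+o(N)$. Consequently
\begin{align*}
d(x,q)^2&=|X_j|^2-2\ip{X_j}\Delta+O(|\Delta|^2)\\
&=|X_j|^2-2\rho_{ji}\ip{e_{ji}(t_{ji})}\Delta-2\rho_{jk}\ip{e_{jk}(t_{jk})}\Delta+o(N)\\
&=|X_j|^2-H_{ij}-U_{ij}+o(N).
\end{align*}
Since $|X_i-Le_{ij}(t_{ij})|^2=|X_i|^2-2y_{ij}$, equation (\ref{r3}) follows from (\ref{radius}).

Finally, (\ref{r4}) follows from (\ref{radius}), Lemma \ref{small} and the identity
\[\sum_i|V_i-V_{i+1}|^2=2\sum_i|V_i|^2-2\ip{V_1+V_3}{V_2+V_4}.\qedhere\]
\end{proof}

Adding the two instances of (\ref{r3}) at the vertex $p_i$, and using (\ref{r1}), we get
\[\delta_{i,i-1}+\delta_{i,i+1}=-Y_{i-1}-Y_{i+1}+H_{i-1}+H_i+C_i+o(N).\]
Add to this the same relation at $p_{i+1}$, and use (\ref{r4}) to eliminate the $Y_j$. The result is
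\begin{equation}\label{key}
I_i=\delta_{i,i-1}+\delta_{i,i+1}+\delta_{i+1,i}+\delta_{i+1,i+2}+\sum_{j=1}^4(\sigma_j-H_j)+o(N).
\end{equation}
Every term on the right is at least $-o(N)$. In particular,
\begin{equation}\label{ineq}
I_i\geq-o(N).
\end{equation}

\begin{prop}\label{vanishing}
For all large $n$ we have $N=0$.
\end{prop}
\begin{proof}
Suppose that $N>0$ along a subsequence. We pass to further subsequences without comment.

\emph{Step 1: weak convergence.} The functions $h_{ij}/N$ and $u_{ij}/N$ are bounded, so they converge weak-$*$ in $L^\infty(\Sp^1)$. By Lemma \ref{weak}, (\ref{r1}) and (\ref{ineq}), the limit satisfies the hypotheses of Proposition \ref{linearprop}, so it lies in $\mathcal G$. By (\ref{orth}) it is also orthogonal to $\mathcal G$. Hence the limit is zero.

\emph{Step 2: $u_{ij}=o(N)$.} Let $|u_{ij}|$ attain its maximum at $t_*$. Write $u_{ij}(t_*)=|u_{ij}(t_*)|\,v$ with $|v|=1$. We may assume that $t_*$ and $v$ converge. The maps $(t_{ij},\chi_{jk}):T\to T$ converge in $C^1$ to an automorphism, so they are diffeomorphisms and their inverses converge in $C^1$. Hence the circles $\Gamma=\{t_{ij}=t_*\}$, parametrized by $s=\chi_{jk}$, converge in $C^1$ to a level circle of $\chi_{ij}$.

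The four forms in (\ref{characters}) are pairwise independent. So if $\{i',j'\}\neq\{i,j\}$, the restriction of $t_{i'j'}$ to $\Gamma$ converges in $C^1$ to a map with non-zero constant derivative. By Step 1 and Lemma \ref{weak}, the restrictions of $H_{i'j'}/N$ and $U_{i'j'}/N$ to $\Gamma$ tend weak-$*$ to zero.

Now take (\ref{ineq}) for the side joining $p_l$ and $p_i$. In view of (\ref{r1}), it reads
\[H_{li}-H_{jk}+U_{lk}+U_{li}+U_{il}+U_{ij}\geq-o(N).\]
Here $U_{ij}$ is the only term belonging to the side $\{i,j\}$. Multiply by $1-\ip v{z(s)}\geq0$ and integrate over $\Gamma$ with respect to $s$. The first five terms contribute $o(N)$, and the last contributes $-\pi|u_{ij}(t_*)|$. Thus $\sup|u_{ij}|=o(N)$.

\emph{Step 3: $h_{ij}=o(N)$.} By Step 2, all $C_i$ are $o(N)$. Inequality (\ref{ineq}) for two opposite sides then gives $H_{ij}=H_{kl}+o(N)$. Choose $t_*$ now to be a maximum point of $|h_{ij}|$, and integrate this relation over $\{t_{ij}=t_*\}$. As in Step 2, $H_{kl}$ contributes $o(N)$. Thus $\sup|h_{ij}|=o(N)$.

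\emph{Step 4: the other quantities.} We now have $I_i=o(N)$, so (\ref{key}) forces $\delta_{ij}=o(N)$ and $\sigma_i=o(N)$. Relations (\ref{r3}) and (\ref{r4}) become
\[2y_{ij}=Y_i-Y_j+o(N),\qquad Y_1+Y_2+Y_3+Y_4=o(N).\]
Since $y_{12}=y_{14}=Y_1=0$, we find in turn that $Y_2$, $Y_4$, $Y_3$ and all $y_{ij}$ are $o(N)$.

Every function in the definition of $N$ is therefore $o(N)$. This contradicts $N>0$.
\end{proof}

\begin{proof}(\textbf{of Theorem \ref{openthm}})
We first prove openness, using the sequence $g_n\to g$ above. For large $n$, Proposition \ref{vanishing} and Lemma \ref{small} give $\Delta_{ij}=0$. So every geodesic of length $L_{ij}$ with initial velocity $e_{ij}(t)$ ends at $p_j$, and each $m_{ij}(t)$ is a critical point of $\Phi_{ij}$. It remains to show that these geodesics are minimal.

Near the model circle $m_{ij}$ use the fixed coordinates
\[(t,r,w)\mapsto\exp_{p_i}(re_{ij}(t)+w),\qquad w\in\Pi_{il},\]
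defined by the model. By Proposition \ref{filling}, the model function $\Phi_{ij}$ equals $\frac14L_{ij}^2+(r-\frac12L_{ij})^2+|w|^2$. So for large $n$, the function $\Phi_{ij}$ of $g_n$ is strictly convex in $(r,w)$ on each slice $\{t=\text{const}\}$ of a fixed tube around that circle. Each slice thus contains at most one critical point. The closed curve $m_{ij}$ of $g_n$ meets every slice, so it contains all critical points in the tube.

The midpoint of a $g_n$-minimal geodesic from $p_i$ to $p_j$ is a minimum point of $\Phi_{ij}$. For large $n$ it lies in the tube, by Proposition \ref{filling}(2). So it is one of the points $m_{ij}(t)$, and $d(p_i,p_j)=L_{ij}$. Hence $c_n$ is a necklace for $g_n$.

For closedness, let metrics $g_n\in\mathcal M(M)$ with necklaces converge to any $g\in\mathcal M(M)$. Along a subsequence, the vertices and the splittings converge, and limits of minimal geodesics are minimal. Adjacent vertices are joined by several minimal geodesics, so their distance is at least the injectivity radius of $g_n$. By Lemmas \ref{convergence} and \ref{distances}, the four limit points are distinct. They form a necklace for $g$.
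\end{proof}

\section{Circle Actions}\label{circle}
Let $M=\CP^2\#\CP^2$, and let $g\in\mathcal M(M)$ have a non-trivial Killing field. Then a circle acts effectively and isometrically on $M$. We recall three known facts.

First, the fixed set of a circle action has the same Euler characteristic as $M$, and the sum of its rational Betti numbers is at most that of $M$ \cite{Bredon}. Its components are orientable and have even codimension. In our case it therefore consists of points and $2$-spheres, with total Euler characteristic $4$.

Second, at an isolated fixed point the action has coprime weights $\alpha_j,\beta_j\geq1$ and an orientation sign $\varepsilon_j$. The $G$-signature theorem \cite{AS} gives the identity of meromorphic functions
\begin{equation}\label{signature}
2=-\sum_j\varepsilon_j\cot(\alpha_j\phi)\cot(\beta_j\phi)+\frac{e}{\sin^2\phi},
\end{equation}
where $e$ is the sum of the self-intersections of the fixed spheres. Letting the imaginary part of $\phi$ tend to infinity, we get $\sum\varepsilon_j=2$. So the fixed set consists either of four points, or of two points and a sphere.

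Third, $M/\Sp^1$ is an Alexandrov space of nonnegative curvature \cite{BGP}. Its boundary is the fixed sphere, if there is one. By theorems of G. Perelman, the distance to the boundary of such a space is concave, and its double along the boundary again has nonnegative curvature; see \cite{Pet07,Pet97}.

The space of directions of $M/\Sp^1$ at an isolated fixed point with weights $\alpha,\beta$ is the quotient $Q_{\alpha,\beta}=\Sp^3/\Sp^1$. The next two lemmas contain the angle count of \cite{HK} and its equality case; compare \cite{GW}.

\begin{lemma}\label{directions}
The space $Q_{\alpha,\beta}$ has the following properties.
\begin{enumerate}
\item Its diameter is at most $\pi/2$. Two orbits at distance $\pi/2$ are the unit circles of two orthogonal planes.
\item The three distances between any three points have sum at most $\pi$.
\item If this sum equals $\pi$ and $\alpha,\beta\geq2$, then one of the distances is $\pi/2$.
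\end{enumerate}
\end{lemma}
\begin{proof}
If two orbits have distance at least $\pi/2$, all inner products between their points are nonpositive. Each orbit has mean zero, so these inner products vanish. Each orbit spans at least a plane, and (1) follows.

The metric of $Q_{\alpha,\beta}$ is
\[d\rho^2+\frac{\sin^2\rho\cos^2\rho}{\alpha^2\cos^2\rho+\beta^2\sin^2\rho}\,d\vartheta^2,\qquad0\leq\rho\leq\frac\pi2,\quad\vartheta\in\Sp^1.\]
So the identity map from the round sphere $Q_{1,1}$ of radius $1/2$ does not increase lengths. This gives (2).

In the situation of (3), the three points have the same mutual distances in $Q_{1,1}$. Suppose that no two are antipodal there. Then the three minimal arcs between them form a great circle, and each arc keeps its length and is minimal in $Q_{\alpha,\beta}$. Only meridian arcs keep their length, so the circle passes through both poles. The poles are antipodal, so one of them is interior to an arc. This is impossible, because the cone angles $2\pi/\alpha$ and $2\pi/\beta$ at the poles are less than $2\pi$.
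\end{proof}

\begin{lemma}\label{tetra}
Let $o_1,\dots,o_4$ be distinct points of a compact Alexandrov space of nonnegative curvature, each with a space of directions of the form $Q_{\alpha,\beta}$. For any choice of minimal geodesics between them, all angles equal their comparison angles, and the three angles at each point have sum $\pi$. Moreover, complementary pairs of points have equal distances.
\end{lemma}
\begin{proof}
The twelve comparison angles have sum $4\pi$. The actual angles are at least as large, and by Lemma \ref{directions}(2) their sum at each point is at most $\pi$. So equality holds everywhere. No angle exceeds $\pi/2$, so the comparison triangles are non-degenerate.

Place the comparison triangle of $o_1o_2o_3$ in the plane, and attach the other three along its sides. As the angle sums are $\pi$, they form one large triangle whose sides have midpoints $o_1,o_2,o_3$. The side through $o_1$ has length $2d(o_1,o_4)$, and it is twice as long as the segment $o_2o_3$. The other two pairs are treated in the same way.
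\end{proof}

\begin{proof}(\textbf{of Theorem \ref{circlethm}})
Distances between fixed points are the same in $M$ and in $M/\Sp^1$, and the set of minimal geodesics joining two fixed points is invariant under the action.

\emph{Case 1: four isolated fixed points.} We may assume $\varepsilon_1=\varepsilon_2=\varepsilon_3=1$ and $\varepsilon_4=-1$. We claim that at some fixed point both weights are at least $2$. Otherwise we may take all $\beta_j=1$, and (\ref{signature}) becomes
\[\cot(\alpha_1\phi)+\cot(\alpha_2\phi)+\cot(\alpha_3\phi)-\cot(\alpha_4\phi)=-2\tan\phi.\]
The residue at $0$ gives $1/\alpha_4=1/\alpha_1+1/\alpha_2+1/\alpha_3$. Hence $\alpha=\max(\alpha_1,\alpha_2,\alpha_3)$ satisfies $\alpha\geq3\alpha_4$. Then the left side has a pole at $\pi/\alpha$ and the right side does not. This contradiction proves the claim.

Apply Lemma \ref{tetra} to the four fixed points in $M/\Sp^1$. By the claim and Lemma \ref{directions}(3), one of the comparison triangles has a right angle. Complementary pairs have equal distances, so the points can be labeled to have the distances of consecutive vertices of a rectangle. At each $p_i$, the directions toward $p_{i-1}$ and $p_{i+1}$ then make the angle $\pi/2$. Lemma \ref{directions}(1) provides the splittings of a necklace.

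\emph{Case 2: two isolated fixed points $p_1,p_2$ and a fixed sphere $S$.} Let $p_1',p_2'$ be the mirror images of $p_1,p_2$ in the double of $M/\Sp^1$. Lemma \ref{tetra}, applied to these four points, gives $d(p_1,p_1')=d(p_2,p_2')$. So $p_1$ and $p_2$ have the same distance $b$ from $S$. Let $p_4$ and $p_3$ be points of $S$ nearest to $p_1$ and $p_2$, respectively, and put $a=d(p_1,p_2)$.

By concavity, the distance to $S$ is at least $b$ along a minimal geodesic from $p_1$ to $p_2$. So this geodesic makes an angle of at least $\pi/2$ at $p_1$ with a minimal geodesic to $p_4$, and likewise at $p_2$ with one to $p_3$. By Lemma \ref{directions}(1), both angles equal $\pi/2$, and the splittings of Definition \ref{necklace} exist at $p_1$ and $p_2$.

The point $p_4$ is the midpoint of a minimal geodesic from $p_1$ to $p_1'$, so Lemma \ref{tetra} gives $d(p_2,p_1')^2=a^2+4b^2$. Inequality (\ref{midpoint}) holds for minimal geodesics in the double, and it yields $d(p_2,p_4)\geq D$. The opposite inequality follows from (\ref{hinge}) at $p_1$. In the same way $d(p_1,p_3)=D$. Finally, $p_4$ has distance $D$ from both $p_2$ and $p_2'$, and $p_3$ is a midpoint between these two points. Hence
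\[d(p_3,p_4)^2\geq D^2-b^2=a^2.\]
By Proposition \ref{filling}, the points $p_1,\dots,p_4$ form a necklace.
\end{proof}

\begin{proof}(\textbf{of Theorem \ref{main}})
Let $\mathcal N\subset\mathcal M(M)$ be the set of metrics with a necklace. It contains $g_0$ by Theorem \ref{circlethm}. By Theorem \ref{openthm}, it contains $\mathcal C$ and has the form $\mathcal U\cap\mathcal M(M)$ for a $C^2$-open set $\mathcal U$ of metrics. Theorem \ref{kleinthm} supplies the Klein bottles.
\end{proof}

\begin{proof}(\textbf{of Corollary \ref{stableHK}})
The limit metric has $\KK\geq0$ and an isometric circle action. By \cite{GW}, a closed simply connected four-manifold with such a metric is diffeomorphic to $\Sp^4$, $\CP^2$, $\Sp^2\times\Sp^2$, $\CP^2\#\overline{\CP}{}^2$ or $\CP^2\#\CP^2$. The third and fourth are not definite, and Theorem \ref{main} excludes the fifth.
\end{proof}

\begin{proof}(\textbf{of Corollary \ref{alternative}})
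The set $\mathcal N$ is non-empty, open and closed in $\mathcal M(M)$, and invariant under diffeomorphisms. It contains no metric with $\KK>0$. If such a metric exists, then $\mathcal N$ and its complement disconnect the quotient.
\end{proof}

\end{document}
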